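# Critical point shift and infinite order transition for the hierarchical pinning model in a correlated environment

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the hierarchical pinning model with Gaussian disorder of covariance $\kappa^{d(i,j)}$, in the whole summable range $0\le\kappa<1/2$. For relevant and marginal disorder we determine the difference between the quenched and annealed critical points up to multiplicative constants. Whenever these points differ, the quenched transition is of infinite order: at distance $\varepsilon$ from criticality the free energy is at most $\exp(-\varepsilon^{-1/2+o(1)})$. The exponent $1/2$, predicted by Tang and Chaté and by Derrida and Retaux, is exact if $\kappa<1/4$, and for every $\kappa$ if disorder is weak. To our knowledge this is new even for independent disorder. Finally, for slowly decaying correlations the annealed transition is of first order, which disproves a conjecture of Berger and Toninelli.

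## 1. Introduction

Disorder can move a critical point and change the singularity of the free energy there. The Harris criterion [H], extended to correlated disorder in [WH], predicts when this happens from the exponent $\nu$ of the pure system. It does not identify the new singularity. The pinning model on the diamond lattice [DHV] is a natural place to study both questions, because its partition function obeys a quadratic recursion. It has a parameter $B\in(1,2)$, and the marginal value $\nu=2$ corresponds to $B=\sqrt2$.

For independent disorder of small strength $\beta$, the quenched and annealed critical points coincide if $B>\sqrt2$ and differ if $B\le\sqrt2$ [GLT1, GLT2]. In the marginal case a shift of order $e^{-c/\beta^2}$ was predicted in [DHV]. For the non-hierarchical model, the constant $c$ was identified in [BL].

Berger and Toninelli [BT] introduced Gaussian correlations $\kappa^{d(i,j)}$, with $d$ the tree distance. For $\kappa<\min(B^2/4,1/2)$ and small $\beta$ they proved that the annealed model has the pure exponent and that the Harris criterion holds. The shift is of order $\beta^{2/(2-\nu)}$ if $B<\sqrt2$. It lies between $e^{-C/\beta^4}$ and $e^{-c/\beta^{2/3}}$ if $B=\sqrt2$. They left the region $B^2/4\le\kappa<1/2$ open, and conjectured that the annealed transition there is smoother than the pure one.

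On the quenched singularity, the known result is that the free energy vanishes at least quadratically [LT, BT]. The behavior $\exp(-C\varepsilon^{-1/2})$ was predicted in [TC, DR], and a different essential singularity in [M]. The exponent $1/2$ was proved in [CDDHLS] for an integer-valued toy model, whose critical manifold is known exactly [CEGM]. An infinite order transition has also been proved for a particular copolymer model [BGL].

We find the shift up to constants for all $\kappa<1/2$, prove that the quenched transition is of infinite order, and show that the annealed transition becomes sharper, not smoother.

Several ideas come from earlier work. Tilted first moments, and the control of a product of moments by a third moment, are central to the analysis of the toy model [CEGM, CDHLS, CDDHLS]. Here inequalities replace its exact conservation law. Fractional moment criteria go back to [GLT1], and hypercontractivity was used for correlated pinning in [GLZ]. The critical moment exponent of Section 5 has an analogue for directed polymers [JL].

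The paper is organized as follows.

- Section 2 defines the model and collects tools, and Section 3 states the results.
- Section 4 treats the annealed model.
- Section 5 proves a dichotomy for the delocalized phase, and Section 6 computes the shift.
- Section 7 studies the recursion for independent variables near its stable fixed point, and Section 8 deduces the quenched critical behavior.

## 2. Model and preliminaries

### 2.1. The model

Fix $B\in(1,2)$, $\kappa\in[0,1/2)$, $\beta>0$ and $h\in\mathbb R$. The blocks of level $n$ are the sets $\{(k-1)2^n+1,\dots,k2^n\}$. Let $d(i,j)$ be the smallest level of a block containing $i$ and $j$. The disorder $\omega$ is centered Gaussian with $\mathbb E[\omega_i\omega_j]=\kappa^{d(i,j)}$, so $\kappa=0$ is the independent case. Set
$$Z_0=e^{\beta\omega_1+h},\qquad Z_{n+1}=\frac{Z_nZ_n'+B-1}{B},$$
where a prime denotes the same quantity computed on the sibling block.

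We recall the following from [BT, Section 2]. One has $Z_n=\mathbf E_n\exp\sum_{i\le2^n}(\beta\omega_i+h)\delta_i$, where $\delta\in\{0,1\}^{2^n}$ is the $n$-th generation of a Galton–Watson tree. In particular $\log Z_n$ is convex and nondecreasing in $(h,\omega)$. The free energies
$$\mathtt F(h)=\lim 2^{-n}\mathbb E\log Z_n,\qquad \mathtt F^{\rm a}(h)=\lim2^{-n}\log\mathbb EZ_n$$
exist. They are positive exactly for $h>h_c$ and $h>h_c^{\rm a}$ respectively, and $-\infty<h_c^{\rm a}\le h_c\le0$. The pure exponent is $\nu=\log2/\log A$, where $A=2/B$.

Put
$$q=\frac{B-1}B<\frac12,\qquad b=q(1-q),\qquad L=\log\frac1q,\qquad\theta=\frac{\log2}{L}\in(0,1).$$
Then $W_n=Z_n/B$ satisfies $W_{n+1}=W_nW_n'+b$. The map $w\mapsto w^2+b$ has the stable fixed point $q$ and the unstable fixed point $1-q$.

The configuration $\delta\equiv0$ contributes $w_n$ to $W_n$, where $w_0=0$ and $w_{n+1}=w_n^2+b$. Thus $0\le q-w_n\le(2q)^n$. The remainder $Y_n=W_n-w_n$ satisfies
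$$Y_{n+1}=w_n(Y_n+Y_n')+Y_nY_n',\qquad Y_n(h+u)\ge e^uY_n(h)\quad(u\ge0).\tag{2.1}$$

Let $Y\ge0$ be a random variable with $\mathbb E\log(q+Y)<\infty$. The *i.i.d. iteration started from $Y$* is defined by $W_0=q+Y$ and $W_{n+1}=W_nW_n'+b$, with $W_n'$ an independent copy of $W_n$. For it we take $w_n=q$, and we write $\mathfrak f(Y)=\lim2^{-n}\mathbb E\log W_n$.

Constants $c,C$ may change from line to line. They may depend on $B$ and $\kappa$, and on $\beta$ unless stated otherwise. We write $\|f\|_p=(\mathbb E|f|^p)^{1/p}$ for all $p>0$.

### 2.2. Decoupling

Define
$$K_n=1+\sum_{p=1}^n2^{p-1}\kappa^p,\qquad K=\lim K_n=\frac{1-\kappa}{1-2\kappa},\qquad r_n=\frac{2^n\kappa^{n+1}}{K_n},\qquad P_n=\frac K{K_n}.$$
Then $r_n\le\frac12(2\kappa)^n$, $r_{n+1}\le 2\kappa r_n$, $P_n=(1+r_n)P_{n+1}$ and $P_n-1=r_n/(1-2\kappa)$. The next two lemmas are proved in Appendix A.

**Lemma 2.1.** *Let $f,g$ be functions of the disorder in a block of level $n$.*

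1. *Nondecreasing functions of $\omega$ are nonnegatively correlated.*
2. *$\|fg'\|_p\le\|f\|_{p(1+r_n)}\|g\|_{p(1+r_n)}$ for all $p>0$.*
3. *$|\mathrm{Cov}(f,g')|\le r_n\sqrt{\mathrm{Var}f\,\mathrm{Var}\,g}$. Also, $|\mathrm{Cov}(f,g')|\le\frac{2r_n}{p-1}\|f\|_p\|g\|_p$ if $1+r_n<p\le2$.*
4. *For fixed $T$, the joint law of the disorder in $2^T$ blocks of level $n$ is within total variation distance $C_T(2\kappa)^n$ of the product of its marginals.*

For $m\ge1$ let $\lambda_m=\prod_{k\ge m}(w_k/q)=1-O((2q)^m)$ and $\tau_m^2=2^{-m}(K-K_m)$.

**Lemma 2.2.** *For $m\ge1$,*
$$\mathfrak f\big(\lambda_mY_m(h)\big)\le2^m\mathtt F(h)\le\mathfrak f\big(Y_m(h+\tfrac12\beta^2(K-K_m))\big).\tag{2.2}$$
*Moreover, let $\zeta$ be an independent standard Gaussian variable, and let $\mathcal W$ be the i.i.d. iteration started from $Y_m(h+\beta\tau_m\zeta)$. Then $\mathbb EW_{m+n}(h)^\gamma\le\mathbb E\mathcal W_n^\gamma$ for all $n$ and all $\gamma>0$.*

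### 2.3. Finite volume criteria

Let $\bar\theta=(1+\theta)/2$.

**Lemma 2.3.**

1. *For $n\ge1$, $\mathbb E\log W_n\le2^n\mathtt F\le\mathbb E\log W_n+C$. The same holds for $\mathfrak f$.*
2. *At $h=h_c^{\rm a}$ one has $\mathbb EZ_n\le1\le\|Z_n\|_{P_n}$ for all $n$.*
3. *There are $\delta_1>0$ and $n_1$, independent of $\beta$ and $h$, such that $\mathtt F=0$ whenever $\mathbb EY_n^{\bar\theta}<\delta_1$ for some $n\ge n_1$.*

*Proof.* (1) For $n\ge1$ we have $W_nW_n'\le W_{n+1}\le(1+1/b)W_nW_n'$.

(2) By Lemma 2.1,
$$\mathbb EW_{n+1}\ge(\mathbb EW_n)^2+b,\qquad\|W_{n+1}\|_{pP_{n+1}}\le\|W_n\|_{pP_n}^2+b\quad(p\ge1).\tag{2.3}$$
So $\mathbb EZ_n>1$ implies $\mathtt F^{\rm a}>0$. The condition $\|Z_n\|_{P_n}<1$ is open in $h$ and implies $\mathtt F^{\rm a}=0$.

(3) Fix $\gamma\in(\theta,\bar\theta)$, so that $2q^\gamma<1$. Take $n$ large enough that $\gamma P_n\le\bar\theta$. Put $y_n=\|Y_n\|_{\gamma P_n}$ and $g=\gamma P_{n+1}$. By (2.1) and Lemma 2.1(2), $y_{n+1}^g\le y_n^g(2q^\gamma+y_n^g)$. Once $y_n$ is small, it is therefore nonincreasing. ∎

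## 3. Main results

The first theorem removes the condition $\kappa<B^2/4$ from [BT, Theorem 3.3] and gives the exact order in the marginal case.

**Theorem 3.1.** *Let $0\le\kappa<1/2$ and $1<B\le\sqrt2$. Then $h_c>h_c^{\rm a}$ for every $\beta>0$. As $\beta\to0$,*
$$h_c-h_c^{\rm a}\asymp\begin{cases}\beta^{2/(2-\nu)}&\text{if }B<\sqrt2,\\[4pt]\beta^{\log2}\exp\Big(-\dfrac{(1-2\kappa)\log2}{(1-\kappa)\,\beta^2}\Big)&\text{if }B=\sqrt2,\end{cases}$$
*where $\asymp$ means that the ratio lies between positive constants depending only on $B$ and $\kappa$.*

For $B>\sqrt2$ and small $\beta$ the critical points coincide [BT]. The weak disorder criterion is thus settled for all summable correlations.

The second theorem replaces the quadratic bound of [BT, Proposition 3.5] by an essential singularity.

**Theorem 3.2.** *Let $0\le\kappa<1/2$, $B\in(1,2)$ and $\beta>0$, and suppose that $h_c>h_c^{\rm a}$. There is $C$ such that, for small $\varepsilon>0$,*
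$$\mathtt F(h_c+\varepsilon)\le\exp\big(-\varepsilon^{-1/2}|\log\varepsilon|^{-C}\big).\tag{3.1}$$
*Suppose in addition that $\kappa<1/4$, or that $B\le\sqrt2$ and $\beta\le\beta_0(B,\kappa)$. Then*
$$\mathtt F(h_c+\varepsilon)=\exp\big(-\varepsilon^{-1/2+o(1)}\big)\qquad\text{as }\varepsilon\searrow0.\tag{3.2}$$

By Theorem 3.1, the hypothesis $h_c>h_c^{\rm a}$ always holds when $B\le\sqrt2$. In particular (3.2) holds for the model of [DHV] with independent Gaussian disorder, for all $B\le\sqrt2$ and all $\beta>0$.

**Theorem 3.3.** *Suppose that $B^2/4\le\kappa<1/2$ and $\beta>0$, or that $1/4<\kappa<1/2$ and $\beta$ is large. There is $c>0$ such that*
$$cu\le\mathtt F^{\rm a}(h_c^{\rm a}+u)\le u\qquad\text{for all }u\ge0.$$

So the annealed exponent equals $1$ in the region where [BT] conjectured that it exceeds $\nu$. The theorem also shows that the restriction to small $\beta$ in [BT, Theorem 3.1] is necessary when $\kappa>1/4$.

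**Remark 3.4.** We do not prove the finer prediction that $\sqrt\varepsilon\,\log\mathtt F(h_c+\varepsilon)$ converges. We also do not know whether the lower bound in (3.2) holds for $\kappa\ge1/4$ at strong disorder.

## 4. Study of the annealed model

We prove Theorem 3.3. In both of its cases $\kappa>1/4$. The upper bound holds because $\mathtt F^{\rm a}$ is $1$-Lipschitz.

### 4.1. Finite volume critical points

In law, $\beta\omega_i=\sum_{p\ge0}\sqrt{t_p}\,\hat\omega_{I_p(i)}$. Here $t_p=\beta^2(1-\kappa)\kappa^p$, $I_p(i)$ is the block of level $p$ containing $i$, and the $\hat\omega_I$ are independent standard Gaussian variables.

Let $\mathsf W_n(h)$ be the mean of $W_n$ when only the terms $p\le n$ are kept. Decomposing according to $s=\sum\delta_i$, we get $\mathsf W_n(h)=w_n+\int e^{hs}\mathsf m_n(ds)$. The measure $\mathsf m_0$ is carried by $\{1\}$, and
$$\mathsf m_{n+1}=e^{t_{n+1}s^2/2}\,(2w_n\mathsf m_n+\mathsf m_n*\mathsf m_n).$$
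Thus $\mathsf W_{n+1}\ge\mathsf W_n^2+b$. Also $\mathsf W_n\le\mathbb EW_n\le e^{C(4\kappa)^n}\mathsf W_n$, so $\mathtt F^{\rm a}=\sup_n2^{-n}\log\mathsf W_n$.

Define $h_n$ by $\mathsf W_n(h_n)=1-q$. It follows that $h_n$ decreases to $h_c^{\rm a}$.

Let $p_n$ be the probability measure proportional to $e^{h_ns}\mathsf m_n$, and let $\bar s_n$ be its mean. Put $s_n^*=2(h_n-h_{n+1})/t_{n+1}\ge0$. Then $p_0=\delta_1$ and
$$p_{n+1}=e^{t_{n+1}s(s-s_n^*)/2}\,\tilde p_n,\qquad\tilde p_n=(1-\pi_n)p_n+\pi_n\,p_n*p_n,\tag{4.1}$$
where $\pi_n=\frac{1-q-w_n}{1-q+w_n}$ decreases to $\pi:=1-2q=A-1$.

By Jensen's inequality, $\mathtt F^{\rm a}(h)\ge2^{-n}(\log\pi+(h-h_n)\bar s_n)$. It is therefore enough to prove that $\bar s_n\ge c2^n$ for large $n$.

### 4.2. A criterion for a first order transition

**Lemma 4.1.** *There is $C_0=C_0(B,\kappa)$ with the following property. Suppose that, for some $n$, $\ell>0$ and $\eta\in(0,1/2]$,*
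$$p_n([\ell,\infty))\ge\eta,\qquad t_{n+1}\ell^2\ge C_0\log(1/\eta).$$
*Then $\bar s_k\ge c2^k$ for all $k\ge n$.*

*Proof.* Choose $\alpha\in(0,1/4)$ and $\varrho<1$ with $4\kappa\varrho(1-2\alpha)^2\ge1$. Put $\alpha_k=\alpha\varrho^{k-n}$, $\ell_n=\ell$ and $\ell_{k+1}=2(1-2\alpha_k)\ell_k$. Then $\ell_k\ge c2^k$. The sequence $z_k=t_{k+1}\ell_k^2\alpha_k$ is nondecreasing, and $e^{-z_k}\le\pi\eta^2/2$ if $C_0$ is large.

We show by induction that $p_k([\ell_k,\infty))\ge\eta$. If $s_k^*\le2(1-\alpha_k)\ell_k$, then (4.1) gives $p_{k+1}([2\ell_k,\infty))\ge\pi\eta^2e^{2z_k}>1$, which is impossible.

Hence $s_k^*>2(1-\alpha_k)\ell_k$. The density in (4.1) is then at most $1$ on $(0,\ell_k)$ and at most $e^{-z_k}$ on $[\ell_k,\ell_{k+1})$. So
$$p_{k+1}((0,\ell_{k+1}))\le(1-\pi_k)(1-\eta)+\pi_k(1-\eta)^2+e^{-z_k}\le1-\eta.\qquad∎$$

For large $\beta$, Lemma 4.1 applies with $n=0$, $\ell=1$ and $\eta=1/2$.

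### 4.3. The case $\kappa\ge B^2/4$

Suppose that the hypothesis of Lemma 4.1 never holds. Rescale $p_n$, $\tilde p_n$ and $s_n^*$ by setting $x=\sqrt{t_{n+1}}\,s$. Then $p_n([x,\infty))\le2e^{-x^2/C_0}$ for all $x$, so the rescaled means $\bar x_n$ are bounded. Since $p_{n+1}$ and $\tilde p_n$ both have mass one, (4.1) gives
$$\bar x_{n+1}=\sqrt\kappa\,(1+\pi_n)\bar x_n+\sqrt\kappa\int(x-x_n^*)\big(e^{x(x-x_n^*)/2}-1\big)\tilde p_n(dx).$$
The integrand is nonnegative, and $\sqrt\kappa(1+\pi_n)\ge2\sqrt\kappa/B\ge1$. So $\bar x_n$ is nondecreasing and the integrals tend to zero.

Along a subsequence, $p_n\to p\ne\delta_0$ weakly and $x_n^*\to x^*\in[0,\infty]$. The measure $(1-\pi)p+\pi\,p*p$ must then be carried by $\{0,x^*\}$. But if $x>0$ is in the support of $p$, the support of this measure contains both $x$ and $2x$. This contradiction completes the proof of Theorem 3.3. ∎

## 5. A dichotomy in the delocalized phase

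We show that a delocalized system either comes arbitrarily close to the stable fixed point $q$, or is delocalized in the annealed sense too.

We first record a bound on $V_n=\mathrm{Var}\,Z_n$. Let $x_n=\mathbb EZ_n$. Lemma 2.1 gives $\mathbb E[Z_n^2Z_n'^2]\ge(x_n^2+V_n)^2$ and $\mathbb E[Z_nZ_n']\le x_n^2+r_nV_n$. Hence
$$B^2V_{n+1}\ge2x_n^2(1-r_n)V_n+(1-r_n^2)V_n^2.\tag{5.1}$$

**Proposition 5.1.** *Consider either the correlated model, or an i.i.d. iteration with $\mathbb EW_0^4<\infty$ (in which case $r_n=0$ and $Z_n=BW_n$). Suppose that the free energy is zero and that*
$$\liminf_n\mathbb E\min(1,Y_n)>0.$$
*Then $\mathbb EZ_n\le1$ for all $n$. If moreover $W_0$ is not constant, then $B>\sqrt2$.*

*Proof.* Let $a_n(\gamma)=\mathbb EW_n^\gamma$. Since $a_{n+1}\ge a_n^2$, the sequence $a_n(\gamma)$ is bounded if and only if all its terms are at most $1$. The set of $\gamma\in[0,3]$ for which this holds is thus a closed interval $[0,\gamma_c]$.

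*Step 1: growth of products improves integrability.* Let $L'=\log(1/b)$. For $n\ge1$ and $t\ge0$ put
$$T_n(t)=\mathbb E\big[W_n^\gamma(\log(W_n/b)-t)_+\big].$$
We have $W_{n+1}\ge W_nW_n'$, and $(x+x'-t)_+\ge(x-t)_++(x'-t)_+$ for $x,x',t\ge0$. With Lemma 2.1(1), this gives
$$T_{n+1}(t)\ge2a_n(\gamma)\,T_n(t+L').\tag{5.2}$$
The sequence $T_n(0)$ is bounded if $\gamma<\gamma_c$. By Lemma 2.3(1), it is also bounded if $\gamma=0$.

For such $\gamma$, suppose that $\prod_{k=n}^{n+j-1}2a_k(\gamma)\ge c_\gamma e^{\lambda j}$ for all $n,j\ge1$. Then $T_n(jL')\le C_\gamma e^{-\lambda j}$ uniformly in $n$, and hence
$$\gamma_c\ge\min(3,\gamma+\lambda/L').\tag{5.3}$$
Taking $\gamma=0$ gives $\gamma_c>0$.

*Step 2: $\gamma_c>1$.* Suppose not, and let $\gamma\in[\gamma_c/2,\gamma_c)$. For large $n$, $y_n=\mathbb EY_n^\gamma$ lies between a positive constant and $1$. From $Y_{n+1}=Y_nW_n'+w_nY_n'$ and Lemma 2.1(3),
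$$y_{n+1}\le y_n\big(a_n(\gamma)+w_n^\gamma\big)(1+o(1)).$$
Also $a_n(\gamma)-w_n^\gamma\ge c\,\mathbb E\min(1,Y_n)$, with $c$ independent of $\gamma$.

So there is $\lambda>0$, independent of $\gamma$, such that $2a_n(\gamma)\ge e^\lambda y_{n+1}/y_n$ for large $n$. Then (5.3) is contradictory for $\gamma$ close to $\gamma_c$.

Thus $\gamma_c>1$. The sequence $\mathbb EW_n$ is bounded, and (2.3) gives $x_n\le1$.

*Step 3: $\gamma_c\ge\min(3,\log2/\log B)$.* Put $e_n=1-q-\mathbb EW_n\ge0$. By hypothesis, $\mathbb EW_n\ge q+c$ for large $n$. Lemma 2.1(3) then gives
$$e_{n+1}\ge e_n(1-q+\mathbb EW_n)-Cr_n\ge(1+c)e_n-Cr_n.$$
As $e_n$ is bounded, $e_n\le Cr_n$ for large $n$. For $\gamma\ge1$, Jensen's inequality now gives $2a_n(\gamma)\ge2B^{-\gamma}(1-o(1))$. The claim follows from (5.3).

*Step 4.* If $B\le\sqrt2$, then $\gamma_c\ge2$, so $V_n$ is bounded. But $\prod x_n^2(1-r_n)>0$ by Step 3. If $V_0>0$, then (5.1) gives first $\inf V_n>0$ and then $V_n\to\infty$, a contradiction. ∎

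**Corollary 5.2.** *If $B\le\sqrt2$, then $h_c>h_c^{\rm a}$. If $h_c>h_c^{\rm a}$, then $\liminf_n\mathbb E\min(1,Y_n(h_c))=0$.*

*Proof.* The second claim is immediate from Proposition 5.1.

For the first, take $h=h_c^{\rm a}$. Proposition 5.1 shows that $Y_n\to0$ in probability along a subsequence. Since $\mathbb EY_n\le1$, also $\mathbb EY_n^{\bar\theta}\to0$ along it. The condition of Lemma 2.3(3) is open in $h$, so $h_c>h_c^{\rm a}$. ∎

## 6. Disorder relevance: the critical point shift

In this section $B\le\sqrt2$, $\beta$ is small, and constants do not depend on $\beta$. Unless indicated otherwise, $h=h_c^{\rm a}$. By Lemma 2.3(2) at $n=0$, $h_c^{\rm a}=O(\beta^2)$.

### 6.1. Moment estimates

Let $D_n=Z_n-x_n$, $p_n=6P_n$ and $N_n=\|D_n\|_{p_n}$. For $p\in[6,6K]$ and any function $f$ of a block,
$$\|f+f'\|_p\le\tfrac65\|f\|_p+C\|f\|_1.\tag{6.1}$$
Indeed, $|x+y|^p\le\frac54(|x|^p+|y|^p)+C|xy|^{p/2}$. Lemma 2.1(2) gives $\mathbb E|ff'|^{p/2}\le\|f\|_{3p/4}^p$. Finally, $\|f\|_{3p/4}\le\eta\|f\|_p+C_\eta\|f\|_1$ for any $\eta>0$, and $(5/2)^{1/6}<6/5$.

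For $P\in[1,K]$ and $t\ge-1$ we have $(1+t)^P\le1+Pt+C(P-1)(t^2+|t|^{2P})$. With Lemma 2.3(2), this gives
$$0\le1-x_n\le Cr_nN_n^2\qquad\text{whenever }N_n\le1.\tag{6.2}$$
Next,
$$BD_{n+1}=x_n(D_n+D_n')+D_nD_n'-\mathbb E[D_nD_n'].\tag{6.3}$$
Hence $BN_{n+1}\le\frac65N_n+C\sqrt{V_n}+2N_n^2$.

Suppose that $N_n$ is below a small constant, chosen so that $N_n\le0.01$ and $x_n\ge0.99$. Comparing with (5.1),
$$\frac{N_{n+1}}{\sqrt{V_{n+1}}}\le\frac{0.9}{\sqrt{1-r_n}}\,\frac{N_n}{\sqrt{V_n}}+C.$$
The ratio therefore stays bounded. Fix a sufficiently small constant $v_0$ and let $n_\beta=\min\{n:V_n\ge v_0\}$. By induction,
$$N_n\le C\sqrt{V_n}\qquad(n\le n_\beta).\tag{6.4}$$
By (5.1) and (6.2), $n_\beta$ is finite and $V_k\le CV_n$ for $k\le n\le n_\beta$.

### 6.2. The value of $n_\beta$

Dropping the index $n$ on the right, (6.3) gives
$$B^2V_{n+1}=2x^2\big(V+\mathbb E[DD']\big)+4x\,\mathbb E[D^2D']+\mathbb E[D^2D'^2]-\mathbb E[DD']^2.\tag{6.5}$$
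By Lemma 2.1(3), (6.2) and (6.4), $B^2V_{n+1}=2V_n+V_n^2+O(r_nV_n)$ for $n<n_\beta$.

**The case $B<\sqrt2$.** By (5.1), $V_n\ge c(2/B^2)^{n-k}V_k$, so $\sum_{n<n_\beta}V_n\le C$. Therefore $V_n\asymp\beta^2(2/B^2)^n$ for $n\le n_\beta$. Since $2/B^2=A^{2-\nu}$,
$$A^{-n_\beta}\asymp\beta^{2/(2-\nu)}.\tag{6.6}$$

**The case $B=\sqrt2$.** Let $\xi_n$ be the sum of the $\omega_i$ over the block, normalized to have variance one. Write $D_n=\sigma_n\xi_n+R_n$ with $\mathbb E[R_n\xi_n]=0$, and put $\rho_n=\|R_n\|_2$.

Since $\xi_{n+1}$ is a multiple of $\xi_n+\xi_n'$, (6.3) gives $\rho_{n+1}\le\sqrt{1+r_n}\,\rho_n+CV_n$. Also $\rho_0\le CV_0$. Hence $\rho_n\le C(n+1)V_n$.

The conditional mean of $\xi_n'$ given the first block is $r_n\xi_n$ (Appendix A). So
$$\mathbb E[DD']=r\sigma^2+\mathbb E[RR']=rV+O(r\rho^2).$$
Since $\mathrm{Cov}(\xi^2,\xi')=0$,
$$\mathbb E[D^2D']=\mathrm{Cov}(D^2,R')+\mathrm{Cov}\big(R(D+\sigma\xi),\sigma\xi'\big)=O(rV\rho).$$
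For the last term we used Lemma 2.1(3) with $p=3/2$, and $\|R(D+\sigma\xi)\|_{3/2}\le\rho\|D+\sigma\xi\|_6$. Thus (6.5) becomes
$$V_{n+1}=(1+r_n)V_n+\tfrac12V_n^2+O\big((n+1)^2r_nV_n^2\big).$$

Put $U_n=P_nV_n$. Then $U_0=K\beta^2+O(\beta^4)$ and
$$U_{n+1}=U_n+\tfrac12U_n^2+O\big((n+1)^2r_nU_n^2\big).$$
In particular $\sum_{n<n_\beta}U_n^2\le C$. By Taylor expansion, the increments of $2/U_n-\log U_n+n$ are $O(U_n^2+(n+1)^2r_n)$, so their sum is bounded. We conclude that
$$n_\beta=\frac2{K\beta^2}+2\log\frac1\beta+O(1),\qquad A^{-n_\beta}\asymp\beta^{\log2}\,2^{-1/(K\beta^2)}.\tag{6.7}$$

### 6.3. Proof of Theorem 3.1

By Corollary 5.2, (6.6) and (6.7), it remains to show that $h_c-h_c^{\rm a}\asymp A^{-n_\beta}$. For $u>0$ let $G_n=Z_n(h_c^{\rm a}+u)-Z_n(h_c^{\rm a})\ge0$. We claim that there is $c_0>0$ such that
$$\mathbb EG_n\asymp\|G_n\|_{p_n}\asymp uA^n\qquad\text{if }n\le n_\beta\text{ and }uA^n\le c_0.\tag{6.8}$$
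Write $e_n=\mathbb EG_n$ and $g_n=\|G_n\|_{p_n}$. We have $BG_{n+1}=x(G+G')+GD'+G'D+GG'$, and $G_n$ is nondecreasing in $\omega$. As long as $g_n\le0.01$, Lemma 2.1 and (6.1) give
$$Bg_{n+1}\le1.23\,g_n+Ce_n,\qquad Ax_ne_n\le e_{n+1}\le A(e_n+Cr_ng_n+g_n^2).$$
So $g_n/e_n$ stays bounded, $e_n$ grows geometrically, and (6.8) follows.

*Upper bound.* Take $n=n_\beta$ and $u=c_0A^{-n}$. By the Cauchy–Schwarz inequality,
$$\mathbb E\log\frac{Z_n+G_n}{Z_n}\ge\mathbb E\frac{G_n}{Z_n+G_n}\ge\frac{e_n^2}{\mathbb E[G_n(Z_n+G_n)]}\ge c.$$
Since $W_n\ge b$, convexity in $h$ gives $\mathbb E\log W_n(h_c^{\rm a}+Cu)>0$ for large $C$. By Lemma 2.3(1), $h_c\le h_c^{\rm a}+Cu$.

*Lower bound.* Suppose that, along a sequence $\beta\to0$, there are points $h>h_c$ with $(h-h_c^{\rm a})A^{n_\beta}\to0$. By (6.2), (6.4) and (6.8), a subsequence of $W_{n_\beta}(h)$ converges in law. The limit is at least $q$, has mean $1-q$, is not constant, and has a finite sixth moment.

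The i.i.d. iteration with this initial law has constant mean, hence zero free energy. By Proposition 5.1, it satisfies $\mathbb EY_T^{\bar\theta}<\delta_1$ for some $T$.

By Lemma 2.1(4), $Y_{n_\beta+T}(h)$ converges in law to this $Y_T$. By (2.3), it is bounded in $L^1$. Lemma 2.3(3) then gives $\mathtt F(h)=0$ for small $\beta$ in the subsequence, contradicting $h>h_c$. ∎

## 7. The i.i.d. iteration near the stable fixed point

Throughout this section $W_n\ge q$ is an i.i.d. iteration. Constants depend only on $B$, and not on the initial law.

### 7.1. The tilted measure

Let $X_n=\log(W_n/q)\ge0$, so that $X_{n+1}\ge X_n+X_n'-L$. Define a measure $\mu_n$ on $[-L,\infty)$ by $\mu_n(\phi)=\mathbb E[W_n^\theta\phi(\log W_n)]$, and denote its variable by $y$. Set
$$a_n=\mu_n(1)=\tfrac12+u_n,\qquad\Delta_n=\mu_n(y),\qquad\Pi_n=\prod_{k<n}(1+2u_k).$$
Since $q^\theta=1/2$, we have $u_n\ge0$. For $i=0,1,2,3$,
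$$\mu_{n+1}(y^i)=(\mu_n*\mu_n)(y^i)+\mathbb Eg_i(W_nW_n'),\tag{7.1}$$
where
$$g_i(w)=(w+b)^\theta\log^i(w+b)-w^\theta\log^iw.$$

The functions $g_i$ are smooth and bounded on $[q^2,\infty)$. The function $g_0$ decreases from $1/4$ to $0$, with $g_0'<0$. Also $g_1(q^2)=0$ and $g_2(q^2)=-L^2/2$. Hence there is a constant $J$ with
$$g_1\le J(\tfrac14-g_0),\qquad g_2\le-\tfrac12L^2+J(\tfrac14-g_0).$$
Put $\rho_n=\frac14-\mathbb Eg_0(W_nW_n')\ge0$ and $\Lambda_n=\Delta_n+Ju_n$. When $\Delta_0<\infty$, (7.1) gives
$$u_{n+1}=u_n+u_n^2-\rho_n,\qquad\Lambda_{n+1}\le(1+2u_n)\Lambda_n.\tag{7.2}$$

The function $w^\theta(\log w)_-$ is bounded, is Lipschitz in $w^\theta$ on $[q,\infty)$, and equals $L/2$ at $w=q$. So
$$\mu_n(y_+)\le\Delta_n+C,\qquad a_n\le\mu_n(y_+)+C,\qquad|\mu_n(y_+)-\Delta_n-L/2|\le Cu_n.\tag{7.3}$$

**Lemma 7.1.** *For $x\ge0$, $\mathbb P(X_n\ge x)\le C(e^{-\theta x}+2^n\mathfrak f)$. If $\mathfrak f=0$, then $\Delta_n\le0$ and $u_n\le1/2$ for all $n$.*

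*Proof.* As in (5.2), $2^j\mathbb E(X_n-jL)_+\le\mathbb EX_{n+j}\le L+2^{n+j}\mathfrak f$. This proves the tail bound, since $2^{-j}=e^{-\theta jL}$.

Let $0<\gamma<\theta$ and $\varphi(w)=w^\gamma\log w$. For $w\ge q^2$ we have $\varphi(w+b)\ge\varphi(w)$. Indeed, $w^\gamma\ge1/4$ and $(w+b)^\gamma\ge\max(1/2,w^\gamma)$, while the convex function $z\log z$ takes the same value at $1/4$ and $1/2$. Therefore
$$\mathbb E\varphi(W_{n+1})\ge2\,\mathbb E[W_n^\gamma]\,\mathbb E\varphi(W_n),\qquad2\,\mathbb E[W_n^\gamma]\ge2q^\gamma>1.$$
If $\mathfrak f=0$, the tail bound shows that $\mathbb E\varphi(W_n)$ is bounded, so it is never positive. Thus $\gamma\mapsto\mathbb EW_n^\gamma$ is nonincreasing on $[0,\theta)$. Let $\gamma\uparrow\theta$. ∎

By Lemma 7.1 and (7.3), the variables $(q+Y)^\theta$ with $\mathfrak f(Y)=0$ form a uniformly integrable family.

### 7.2. Quadratic growth and stability

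For $N\ge1$ define $\phi_N$ by $\phi_N(0)=0$ and $\phi_N'(y)=3\min(y_+,N)^2$. This function is convex and equals $y_+^3$ for $y\le N$. For $y\ge0$,
$$y\min(y,N)^2\le\phi_N(y)\le3N^2y,\qquad\phi_N'(y)^2\le9y\,\phi_N(y).$$

**Proposition 7.2.** *There is $\delta>0$ such that, if $u_0\le\delta$, $n\le N$, and $\Delta_k\le1$ for all $k\le n$, then*
$$\Pi_n\,\big(1+\mu_0(\phi_N)\big)\le CN^2.$$

*Proof.* By (7.3), $a_k$ and $\mu_k(y_+)$ are bounded for $k\le n$. So we may assume that $N$ is large. Write $\phi=\phi_N$ and $M_k=\mu_k(\phi)\le CN^2$. Since $\Lambda_n\ge-C$, (7.2) gives $\Lambda_k\ge-C\Pi_k/\Pi_n$, that is,
$$\Delta_k\ge-Ju_k-C\,\Pi_k/\Pi_n.\tag{7.4}$$

For all real $y,z$,
$$\phi(y+z)\ge\phi(y)+\phi(z)+z\phi'(y)+y\phi'(z)-\frac{24}N\big(\phi(y)z_++\phi(z)y_+\big).\tag{7.5}$$
To check this, assume $z\le y$.

- If $z\le0$, it follows from convexity.
- If $z\ge0$ and $y+z\le N$, it follows from the binomial formula.
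- Otherwise $y\ge N/2$. Then $\phi(z)+y\phi'(z)\le6Nyz\le24\phi(y)z/N$, and convexity again concludes.

Since $W_{k+1}\ge W_kW_k'$, we have $M_{k+1}\ge(\mu_k*\mu_k)(\phi)$. Integrate (7.5), and use (7.4) and $\mu_k(\phi')\le C\sqrt{M_k}$. This gives
$$M_{k+1}\ge\alpha_kM_k-C\Big(u_k+\frac{\Pi_k}{\Pi_n}\Big)\sqrt{M_k},\qquad\alpha_k=(1+2u_k)\Big(1-\frac CN\Big).$$
Hence $\sqrt{M_{k+1}}\ge\sqrt{\alpha_kM_k}-C(u_k+\Pi_k/\Pi_n)$.

Now $\prod_{j<k}\alpha_j\asymp\Pi_k$. Also $\sum_ku_k\Pi_{k+1}^{-1/2}\le C$, by comparison with the telescoping sum of $\Pi_k^{-1/2}-\Pi_{k+1}^{-1/2}$. Summing over $k<n$,
$$\sqrt{M_0}\le C_1+CN/\sqrt{\Pi_n},$$
with $C_1$ independent of $\delta\le1$. If $\sqrt{M_0}\ge2C_1$, the proof is complete.

Otherwise, for $1\le R\le N$,
$$\mu_0(y_+)\le R\,\mu_0(y>0)+M_0R^{-2}\le2R\delta+4C_1^2R^{-2}.$$
Choose $R$ large and then $\delta$ small. By (7.3), $\Lambda_0\le-L/4$. Then (7.2) and $\Lambda_n\ge-C$ give $\Pi_n\le C$. ∎

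From now on $\delta$ is fixed. If $\mathfrak f=0$ and $u_0\le\delta$, we obtain $\Pi_n\le Cn^2$ for all $n\ge1$.

**Proposition 7.3.** *Let $N$ be large, $\gamma=\theta-1/N$ and $s=(N\log N)^{-2}$. Suppose that $W$ has zero free energy and $u_0\le\delta/2$. Let $\tilde W_0\ge q$ be coupled with $W_0$ so that*
$$\mathbb E\big[\tilde W_0^\gamma;\ \tilde W_0>W_0\,e^{s(1+X_0)}\big]\le N^{-5}.$$
*Then $\mathbb E\tilde W_n^\gamma\le C$ for all $n\le N$. In particular, the free energy of $\tilde W$ is at most $C2^{-N}$.*

*Proof.* Let $H=10N\log N$. Set $\hat W_0=W_0e^{s(1+X_0)}$ if $X_0\le H$, and $\hat W_0=W_0$ otherwise. Then $\hat u_0\le\delta$. We couple all iterations through their initial values.

*Step 1: from $W$ to $\hat W$.* Choose $A_0$ so large that $\psi(w)=w^\theta(A_0+\log w)$ is increasing and concave on $[q^2,\infty)$. Put
$$e_n=\mathbb E[\psi(\hat W_n)-\psi(W_n)]=\hat\Delta_n-\Delta_n+A_0(\hat a_n-a_n).$$
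By concavity, and because $\Delta_n\le0$ and $\hat a_n\ge a_n$,
$$e_{n+1}\le\mathbb E[\psi(\hat W_n\hat W_n')-\psi(W_nW_n')]=2\hat a_n\hat\Delta_n-2a_n\Delta_n+A_0(\hat a_n^2-a_n^2)\le2\hat a_ne_n.$$
Thus $\hat\Delta_n\le e_0\hat\Pi_n$.

For $0\le y\le H$ we have $y^2\le(H/N)(y+\phi_N(y))$. Hence
$$e_0\le Cs\,\mathbb E[W_0^\theta(1+X_0)^2;X_0\le H]\le Cs\log N\,\big(1+\mu_0(\phi_N)\big).$$
In particular $\hat\Delta_0\le1$.

Suppose that $\hat\Delta_k\le1$ for all $k\le n$, where $n<N$. Since $\hat\mu_0(\phi_N)\ge\mu_0(\phi_N)$ and $\hat a_n\le C$, Proposition 7.2 gives
$$\hat\Delta_{n+1}\le Ce_0\hat\Pi_n\le CsN^2\log N\le1.$$
By induction, $\hat a_n\le C$ and $\hat\Pi_n\le CN^2$ for all $n\le N$.

*Step 2: from $\hat W$ to $\tilde W$.* Let $W_0^*=\max(\tilde W_0,\hat W_0)$ and $d_n=\mathbb E[(W_n^*)^\gamma-\hat W_n^\gamma]$. Then
$$d_0\le N^{-5}+\mathbb E\big[(W_0e^{s(1+X_0)})^\gamma;X_0>H\big]\le N^{-5}+Ce^{-H/(2N)}\le CN^{-5}.$$
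By concavity of $w^\gamma$,
$$d_{n+1}\le d_n\big(2\,\mathbb E\hat W_n^\gamma+d_n\big)\le2\hat a_ne^{L/N}(1+d_n)\,d_n.$$
By induction, $d_n\le CN^{-3}$ for $n\le N$. ∎

### 7.3. A lower bound on the free energy

**Proposition 7.4.** *Let $\varepsilon$ be small and $1\le M\le\varepsilon^{-1/4}$. Suppose that $\mathfrak f(Y)=0$, $u_0\le\delta$, $\mu_0(y_+^3)\le M$, and $\Lambda_n\ge0$ for all $n$. Then*
$$\mathfrak f(e^\varepsilon Y)\ge\exp\big(-\varepsilon^{-1/2}(M|\log\varepsilon|)^C\big).$$

*Proof.* Put $t=|\log\varepsilon|$. We know that $-Ju_n\le\Delta_n\le0$ and $\Pi_n\le Cn^2$.

Let $Q_n=\mu_n(y^2)$ and $R_n=\mu_n(y^3)+C$, with $C$ so large that $R_n\ge1+\mu_n(y_+^3)$. For any iteration, the Cauchy–Schwarz inequality and (7.1) give
$$Q_n\le C+\sqrt{\mu_n(y_+)R_n},\qquad R_{n+1}\le2a_nR_n+6(\Delta_n)_+Q_n+C.\tag{7.6}$$

*Step 1: $\Pi_n\ge cn^2/M$.* Since $|\Delta_n|+\rho_n\le Cu_n$, (7.1) gives
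$$Q_{n+1}\le(1+2u_n)Q_n-L^2/2+Cu_n.$$
Divide by $\Pi_{n+1}$ and sum. Since $Q_k\ge0$ and $\sum_{k\ge n}2u_k/\Pi_{k+1}\le1/\Pi_n$,
$$I_n:=\sum_{k\ge n}\frac1{\Pi_{k+1}}\le C\,\frac{Q_n+1}{\Pi_n}.$$
In particular $I_0\le CM$. Then (7.6) gives $R_n\le CM\Pi_n$ and $Q_n\le C\sqrt{M\Pi_n}$.

Therefore $I_n^2\le CM/\Pi_n\le CM(I_n-I_{n+1})$, so $I_n\le CM/n$. Since $\Pi_n$ is nondecreasing, the claim follows.

*Step 2: reduction to small $u_0$.* Since $\Pi_n\le Cn^2$, there is $m\le t^2$ with $u_m\le t^{-3/2}$. By (2.1), $\mathfrak f(e^\varepsilon Y)\ge2^{-m}\mathfrak f(e^\varepsilon Y_m)$. We restart at level $m$, which replaces $M$ by $CMt^4$. So we may assume that $u_0\le t^{-3/2}$ and $M\le\varepsilon^{-1/3}$.

*Step 3: growth of the perturbation.* Tildes refer to the iteration started from $e^\varepsilon Y$. Put
$$d_n=\tilde a_n-a_n\ge0,\qquad\varsigma_n=\tilde\rho_n-\rho_n\ge0,\qquad D_n=\tilde\Delta_n-\Delta_n.$$
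Concavity of $w^\theta$ gives $d_0\le C\varepsilon u_0$. The function $w^\theta\log w$ is increasing on $[q,\infty)$, and $\log(\tilde W_0/W_0)\ge\varepsilon/2$ when $W_0\ge1$. So $D_0\ge c\varepsilon\mu_0(y_+)\ge c\varepsilon$ by (7.3).

From $d_{n+1}=(a_n+\tilde a_n)d_n-\varsigma_n$ we get
$$d_n\le d_0\tilde\Pi_n,\qquad\sum_k\varsigma_k/\tilde\Pi_{k+1}\le d_0.$$
On $[q^2,\infty)$ we have $|g_1'(w)|\le C(1+\log_+w)w^{\theta-2}$ and $|g_0'(w)|\ge cw^{\theta-2}$. Separating $w\le\varepsilon^{-2}$ from $w>\varepsilon^{-2}$ gives $|g_1'(w)|\le Ct|g_0'(w)|+C\varepsilon w^{\theta-1}$. Hence, by (7.1),
$$D_{n+1}\ge2\tilde a_nD_n-2Ju_nd_n-Ct\varsigma_n-C\varepsilon\tilde a_nd_n.$$
For $n\le1/\varepsilon$ we have $\sum_{k<n}u_k\le Ct$. It follows that $D_n/\tilde\Pi_n\ge D_0-Ctd_0\ge c\varepsilon$, and so
$$\tilde\Delta_n\ge c\,\varepsilon\,\tilde\Pi_n-C\qquad(n\le1/\varepsilon).\tag{7.7}$$

*Step 4: locating the mass.* Let $n$ be the first level with $\tilde\Delta_n\ge t^2$. Since $\tilde\Pi_k\ge\Pi_k$, Step 1 and (7.7) give $n\le Ct\sqrt{M/\varepsilon}$.

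For $k<n$ we have $\tilde a_k+\tilde\mu_k(y_+)\le Ct^2$ and $\tilde\Pi_k\le Ct^2/\varepsilon$. Thus $\tilde\Pi_n\le Ct^4/\varepsilon$. By (7.6),
$$\tilde R_{k+1}^{1/2}\le(2\tilde a_k\tilde R_k)^{1/2}+Ct^3\qquad(k<n).$$
Since $\sum_{k\le n}\tilde\Pi_k^{-1/2}\le Ct\sqrt M$, we get $\tilde R_n\le Ct^8M\tilde\Pi_n\le Ct^{12}M/\varepsilon$.

Let $H=t^7\sqrt{M/\varepsilon}$. The region $y>H$ contributes at most $\tilde R_n/H^2\le1$ to $\tilde\Delta_n$. The interval $[1,H]$ is covered by $O(t)$ dyadic intervals. So there is $\ell\in[1,H]$ with
$$\ell\,\tilde\mu_n([\ell,2\ell])\ge ct.\tag{7.8}$$
The left side is at most $\ell e^{2\ell}$, so $\ell$ is large.

*Step 5: such a mass forces localization.* We claim that
$$2^{n+\ell/L}\,\mathfrak f(e^\varepsilon Y)\ge e^{-18\ell\log\ell},$$
which proves the proposition. Suppose not. Then Lemma 7.1 gives
$$\mathbb P(\tilde X_k\ge x)\le Ce^{-\theta x}\qquad(k\le n+\ell/L,\quad x\le18\ell\log\ell).\tag{7.9}$$
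For $x\le z$ define the nondecreasing function $\Psi_{x,z}(v)=e^{\theta\min(v,z)}\mathbf 1_{v\ge x}$, and put $\mathfrak m_k(x,z)=x\,\mathbb E\Psi_{x,z}(\tilde X_k)$. We show that, for large $x$ and levels in the range of (7.9),
$$\mathfrak m_{k+\lfloor x/(2L)\rfloor}(x/2,2z)\ge c_1\,\mathfrak m_k(x,z)^2.\tag{7.10}$$
For $i\le x/(2L)$ put
$$f_i=\mathbb E\Psi_{x-iL,\,z-iL}(\tilde X_{k+i}),\qquad f_i^*=\mathbb E\Psi_{x-iL,\,2z-iL}(\tilde X_{k+i}).$$
Use $\tilde X_{k+i+1}\ge\tilde X_{k+i}+\tilde X_{k+i}'-L$ and $e^{-\theta L}=1/2$. Distinguishing whether one or both summands are at least $x-iL$, we obtain
$$f_{i+1}\ge(1-Ce^{-\theta x/2})f_i,\qquad f_{i+1}^*\ge(1-Ce^{-\theta x/2})f_i^*+\tfrac12f_i^2.$$
Iterating gives (7.10).

By (7.8), $c_1\mathfrak m_n(\ell,3\ell)\ge e$. Apply (7.10) $j$ times, where $3\log\ell\le2^j<6\log\ell$. At some level $k\le n+\ell/L$ we find
$$c_1\mathfrak m_k(2^{-j}\ell,\,3\cdot2^j\ell)\ge e^{2^j}\ge\ell^3.$$
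But (7.9) gives $\mathfrak m_k(x,z)\le Cxz$, which here is $O(\ell^2)$. This is a contradiction. ∎

## 8. The quenched critical behavior

We prove Theorem 3.2, so $h_c>h_c^{\rm a}$. Unless indicated otherwise, $W_n$ and $Y_n$ now refer to the correlated model at $h=h_c$.

### 8.1. Good levels

By (2.2), $\mathfrak f(\lambda_mY_m)=0$ for every $m\ge1$. Put $u^{(m)}=\mathbb E(q+\lambda_mY_m)^\theta-\frac12$, and call $m$ *good* if $u^{(m)}\le\delta/3$. By Corollary 5.2 and uniform integrability, there are infinitely many good levels.

**Lemma 8.1.** *The following hold with constants independent of $\beta$.*

1. *There is $T_0$ such that every sufficiently large good level is followed by another within $T_0$ steps.*
2. *For every $\eta>0$ there are $m_\eta$ and $C_\eta$ such that, if $[m_\eta,n]$ contains a good level, then*
$$\prod_{k=n}^{n+j-1}\max(1,2\,\mathbb EW_k^\theta)\le C_\eta e^{\eta j}\qquad\text{for all }j.$$

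*Proof.* Let $m$ be good, and let $u_i$ refer to the i.i.d. iteration started from $\lambda_mY_m$. Fix $T$. Lemma 2.1(4), the convergence $\lambda_m\to1$ and uniform integrability give
$$u^{(m+i)}=u_i+o(1)\qquad(i\le T)$$
as $m\to\infty$, uniformly in $\beta$.

By Proposition 7.2, $\Pi_T\le CT^2$. So $u_i\le\delta/4$ for some $1\le i\le T_0$, which proves (1).

For (2), note that $\mathbb EW_k^\theta\le\lambda_k^{-1}(\frac12+u^{(k)})$. The $T$ factors following a large good level thus have product at most $CT^2$. The next good level is reached after at most $T_0$ further bounded factors. Choose $T$ large in terms of $\eta$. ∎

### 8.2. Proof of the upper bound (3.1)

We apply Proposition 7.3 twice. The first application gives a rough bound, which serves as input for the second.

**Lemma 8.2.** *There is $C_0$ such that $\mathbb E\big(q+Y_N(h_c+N^{-C_0})\big)^{\theta/2}\le C$ for all large $N$.*

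*Proof.* By Lemma 8.1(1), choose a good level $j\le C\log N$ with $(2\kappa)^j+(2q)^j\le N^{-7}$. Take $C_0$ so large that $\eta=N^{-C_0}$ satisfies $\eta2^{j/2}\le N^{-7}$. Let
$$W_0^\circ=q+\lambda_jY_j(h_c),\qquad\tilde W_0=q+Y_j(h_c+\eta+\beta\tau_j\zeta).$$
Adding $\eta+\beta\tau_j\zeta$ to $h$ affects only the normalized block sum $\xi_j$. It changes its mean and variance by $O(N^{-7})$. The corresponding density $\varphi$ satisfies $|\log\varphi|\le CN^{-7}(1+\xi_j^2)$, so $\|\varphi-1\|_{\theta N}\le CN^{-6}$.

Couple the two environments maximally. Where they agree, $\tilde W_0\le W_0^\circ/\lambda_j$. With $\gamma=\theta-1/N$, Hölder's inequality bounds the contribution of the complement to $\mathbb E\tilde W_0^\gamma$ by
$$\mathbb E\big[(q+Y_j)^\gamma(\varphi-1)_+\big]\le C\|\varphi-1\|_{\theta N}\le N^{-5}.$$
Proposition 7.3 and Lemma 2.2 now give $\mathbb EW_N(h_c+\eta)^\gamma\le C$. ∎

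For a large level $m$, put $X(h)=\log(1+Y_m(h)/q)$ and $X^*=X(h_c+m^{-C_0})$. The function $X$ is convex and nonnegative. With Lemma 8.2, this gives
$$X(h_c+\varepsilon)\le X(h_c)+\varepsilon m^{C_0}X^*\quad(0\le\varepsilon\le m^{-C_0}),\qquad\mathbb Ee^{\theta X^*/2}\le C.\tag{8.1}$$

Let $N$ be large and $\varepsilon=N^{-2}(\log N)^{-C_0-4}$. Choose a good level $m\asymp\log N$ with $(2\kappa)^m+(2q)^m\le N^{-3}$. Let $X_0=\log(1+\lambda_mY_m/q)$, so that $X(h_c)\le X_0+CN^{-3}$. Consider the event
$$\mathcal E=\{X^*>4X_0+(40/\theta)\log N\}.$$
Outside $\mathcal E$, (8.1) gives $X(h_c+\varepsilon)\le X_0+(N\log N)^{-2}(1+X_0)$. On $\mathcal E$ it gives $X(h_c+\varepsilon)\le X^*/3+1$. Hence
$$\mathbb E\big[e^{\theta X(h_c+\varepsilon)};\mathcal E\big]\le CN^{-40/6}\le N^{-5}.$$
Proposition 7.3 yields $\mathfrak f(Y_m(h_c+\varepsilon))\le C2^{-N}$. By (2.2), $\mathtt F(h_c+\varepsilon/2)\le C2^{-N}$. Since $\mathtt F$ is monotone, (3.1) follows. ∎

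### 8.3. Proof of the lower bound in (3.2)

The additional hypothesis of Theorem 3.2 is used only in the next lemma.

**Lemma 8.3.** *Suppose that $\kappa<1/4$, or that $B\le\sqrt2$ and $\beta$ is small. For every $\varrho\in(0,1)$ there is $c>0$ such that $\mathbb EW_k^{\theta+c\varrho^k}\le C$ for all large $k$.*

*Proof.* Let $a_k=\mathbb EW_k^\theta$ and $d_k(\eta)=(\mathbb EW_k^{\theta+\eta}-a_k)_+$. The function $d_k$ is convex and vanishes at $0$.

Let $r_k\le\eta\le\bar\theta-\theta$ and $\gamma=\theta+\eta-r_k$. Lemma 2.1 gives
$$\mathbb E(W_kW_k')^\gamma\le\|W_k\|_{\theta+\eta}^{2\gamma}\le(a_k+d_k(\eta))^2+C\eta,\qquad\mathbb E(W_kW_k')^\theta\ge a_k^2.$$
The function $(w+b)^\gamma-w^\gamma$ is Lipschitz in $\gamma\in[\theta,\bar\theta]$, uniformly in $w\ge0$. Therefore
$$d_{k+1}(\eta-r_k)\le\big(2a_k+d_k(\eta)\big)d_k(\eta)+C\eta.$$

Fix $\varrho\in(2\kappa,1)$ and a level $n$. Let $\eta_n\ge(2\kappa)^n/(1-\sqrt\varrho)$ and $\eta_k=\eta_n\varrho^{k-n}$ for $k\ge n$. Then $\eta_{k+1}\le\sqrt\varrho\,(\eta_k-r_k)$. By convexity, $\mathsf d_k=d_k(\eta_k)$ satisfies
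$$\mathsf d_{k+1}\le\sqrt\varrho\,(2a_k+\mathsf d_k)\,\mathsf d_k+C\eta_k.$$
By Lemma 8.1(2), there are $n_\varrho$ and $\delta_\varrho>0$, independent of $\beta$, such that $\mathsf d_k\to0$ provided that
$$[n_\varrho,n]\text{ contains a good level}\qquad\text{and}\qquad\eta_n+\mathsf d_n\le\delta_\varrho.\tag{8.2}$$

It suffices to verify (8.2) for $\varrho=\kappa+1/2$. Indeed, the resulting sequence $\eta_k$ then provides a starting point, at a late enough level, for any larger $\varrho$.

Take $\eta_n=C(2\kappa)^n+4^{-n}$. Log-convexity of moments shows that $\mathsf d_n$ is small if $\eta_n(1+\log_+\mathbb EW_n^2)$ is small. One always has $\mathbb EW_n^2\le e^{C2^n}$, since $\mathrm{Var}\sum\omega_i\delta_i\le K2^n$ for every configuration $\delta$. If $\kappa<1/4$, then $2^n\eta_n\to0$, so (8.2) holds at all large good levels.

Now let $B\le\sqrt2$, and consider any sequence $\beta\to0$. By Section 6, there is $n'=n_\beta-O(1)$ with $(h_c-h_c^{\rm a})A^{n'}\le c_0$. By (6.4) and (6.8), $W_{n'}$ is bounded in $L^{p_{n'}}$. Its variance is bounded below, since $\mathrm{Var}(Z_{n'}(h_c^{\rm a})+G_{n'})\ge V_{n'}\ge c$ by Lemma 2.1(1).

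Pass to a subsequence along which $W_{n'}$ converges in law. By (2.3) and Lemma 2.1(4), the inequalities $\mathbb E\log W_{n'+T}\le0$ pass to the limit. So the limiting i.i.d. iteration has zero free energy.

By Proposition 5.1, there is a fixed $T$ such that $n=n'+T$ is good far enough along the subsequence. Since $\mathbb EW_n^2\le C_T$ and $n\to\infty$, (8.2) holds there. The sequence was arbitrary, so (8.2) holds at some level for every small $\beta$. ∎

Let $\varepsilon$ be small. Choose a good level $m\asymp|\log\varepsilon|$ such that
$$\varepsilon_m:=\tfrac12\beta^2(K-K_m)-\log\lambda_m\le\varepsilon/2.$$
Let $h^*$ be the largest $h$ with $\mathfrak f(\lambda_mY_m(h))=0$. By (2.1) and (2.2), $h_c\le h^*\le h_c+\varepsilon_m$. We check the hypotheses of Proposition 7.4 for $Y=\lambda_mY_m(h^*)$.

- *The condition $\Lambda_n\ge0$.* If $\Lambda_n<0$ for some $n$, the same holds for slightly larger $h$. Then (7.2) gives $\Delta_k<0$ for all $k\ge n$, so the free energy vanishes there. This contradicts the definition of $h^*$.

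- *The condition $u_0\le\delta$.* By (8.1), $X(h^*)-X(h_c)\to0$ in probability. Uniform integrability gives $u_0\le u^{(m)}+o(1)\le\delta$.

- *The third moment.* Fix $\varrho\in(\max(2\kappa,2q),1)$, so that $\varepsilon_mm^{C_0}=o(\varrho^m)$. Hölder's inequality, (8.1) and Lemma 8.3 give $\mathbb Ee^{(\theta+c\varrho^m/2)X(h^*)}\le C$. Thus $\mu_0(y_+^3)\le C\varrho^{-3m}$. As $\varrho$ can be arbitrarily close to $1$, we may take $M=\varepsilon^{-o(1)}$.

Finally, (2.1), (2.2) and Proposition 7.4 give
$$\mathtt F(h_c+\varepsilon)\ge2^{-m}\,\mathfrak f(e^{\varepsilon/2}Y)\ge\exp\big(-\varepsilon^{-1/2-o(1)}\big).$$
This completes the proof of Theorem 3.2. ∎

## Appendix A. Gaussian comparison

*Proof of Lemma 2.1.* Part (1) is Pitt's theorem [P]: a Gaussian vector with nonnegative covariances is positively associated.

The constant vector is an eigenvector of the covariance matrix of a block of level $n$, with eigenvalue $K_n$. The covariance between two distinct blocks is constant. Hence the normalized block sums $\xi_n=(2^nK_n)^{-1/2}\sum\omega_i$ are independent of the deviations from the block averages, and these deviations are independent for distinct blocks. Two distinct block sums have correlation at most $r_n$, with equality for siblings. This proves (4).

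It also shows that $\mathbb E[fg']=\mathbb E[\bar f\,T_{r_n}\bar g]$. Here $\bar f=\mathbb E[f\mid\xi_n]$, and $T_r$ is the Ornstein–Uhlenbeck operator with correlation $r$.

Nelson's theorem [N] states that $T_r:L^p\to L^{p'}$ is a contraction when $1<p\le p'$ and $r^2\le(p-1)/(p'-1)$. With Hölder's inequality, this gives (2).

On centered functions in $L^2$, $T_r$ has norm $r$. This gives the first bound in (3). The second follows from the factorization $T_r=T_{\sqrt{p-1}}\,T_{r/(p-1)}\,T_{\sqrt{p-1}}$ and Nelson's theorem. ∎

*Proof of Lemma 2.2.* Let $W^\circ$ and $Y^\circ$ denote the model in which the blocks of level $m$ are made independent, with unchanged marginals.

*Lower bound.* Let $x=\log W_n$ and $x'=\log W_n'$. For smooth convex $\psi$, making $x$ and $x'$ independent decreases $\mathbb E\psi(x+x')$ by
$$\iint\psi''(s+t)\,\mathrm{Cov}(\mathbf 1_{x>s},\mathbf 1_{x'>t})\,ds\,dt\ge0.$$
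The variable $\log W_{n+1}$ is a nondecreasing convex function of $x+x'$. By induction, $\mathbb E\psi(\log W_n^\circ)\le\mathbb E\psi(\log W_n)$ for all nondecreasing convex $\psi$.

Next, let $\mathcal Y$ be the i.i.d. iteration started from $\lambda_mY_m$. Since $\lambda_{k+1}=\lambda_kq/w_k\le1$, induction in (2.1) gives $\mathcal Y_n\le\lambda_{m+n}Y^\circ_{m+n}$. This proves the left inequality in (2.2).

*Upper bounds.* The true covariance matrix differs from that of independent blocks by a symmetric matrix with nonnegative entries. This matrix is constant on pairs of blocks and has row sums at most $K-K_m$. As a quadratic form, it is therefore at most $K-K_m$ times the orthogonal projection onto vectors that are constant on blocks.

So the expectation of a convex function of $\omega$ can only increase if we make the blocks independent and add to each block an independent constant field $\tau_m\zeta$. This applies to $W_{m+n}^\gamma$ and to $\log W_{m+n}$. Replacing $w_k$ by $q$ in (2.1) increases these quantities further, which proves the moment bound.

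For the right inequality in (2.2), average over the variables $\zeta$ inside the logarithm, using Jensen's inequality. A block with $S\le2^m$ contacts receives the factor $e^{\beta^2\tau_m^2S^2/2}\le e^{\beta^2(K-K_m)S/2}$, which is the stated shift of $h$. ∎
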